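\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsthm,amsmath,amssymb,dsfont}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\eps}{\varepsilon}
\newcommand{\1}{\mathds{1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bV}{\mathbb{V}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\dG}{\mathrm{d}\Gamma}
\newcommand{\Tr}{\operatorname{Tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
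\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\wick}[1]{{:}\,#1\,{:}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\allowdisplaybreaks

\title[Bogoliubov dynamics at positive temperature]{Bogoliubov correction to the Gross--Pitaevskii dynamics at positive temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider bosons on the three-dimensional torus with a repulsive interaction $N^2w(N(x-y))$, at a temperature equal to any fixed fraction of the critical one. A positive fraction of the particles then lies outside the condensate. We prove that the Schr\"odinger evolution of the full many-body density matrix is approximated in trace norm by an explicit state. In this state the condensate solves the Gross--Pitaevskii equation, and its thermal fluctuations are transported by the Bogoliubov equation. The interaction, the condensate and the time are not assumed to be small.
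\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the trace norm approximation of the evolution
\begin{equation}\label{eq:evolution}
\rho_N(t)=e^{-itH_N}\rho_N(0)\,e^{itH_N}
\end{equation}
of a density matrix on the bosonic Fock space $\cF$ over $L^2(\bT)$, where $\bT=\R^3/\Z^3$. The Hamiltonian is
\[
H_N=\dG(-\Delta+U-\mu_N)+\frac12\iint N^2w(N(x-y))\,a_x^*a_y^*a_ya_x\dd x\dd y .
\]
The external potential $U$ is real and smooth. The function $w\not\equiv 0$ on $\R^3$ is non-negative, bounded, radial and compactly supported, and its rescaled version is periodized. The constant $\mu_N$, fixed below, only produces a phase. The number of particles is of order $N$, so this is the Gross--Pitaevskii regime. It is the endpoint $\beta=1$ of the family of interactions $N^{3\beta-1}w(N^\beta x)$.

We take the temperature $T=\tau N^{2/3}$ with $\tau>0$ fixed, which is the order of the critical temperature for Bose--Einstein condensation. The gas consists of a condensate $u$ and a thermal cloud, each with a number of particles of order $N$. The long waves in the cloud make the condensate fluctuate by a relative amount $N^{-1/6}$. We describe these fluctuations by a probability measure $\nu$ on classical fields, and associate with $(u,\nu)$ an explicit state $\Gamma_N[u,\nu]$. Our result is that
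\begin{equation}\label{eq:informal}
\rho_N(0)\approx\Gamma_N[u(0),\nu(0)]\quad\Longrightarrow\quad \rho_N(t)\approx\Gamma_N[u(t),\nu(t)]
\end{equation}
in trace norm. Here $u(t)$ solves the Gross--Pitaevskii equation and $\nu(t)$ is transported by its linearization.

At zero temperature, norm approximations are known in the mean-field regime \cite{GMM,LNS}. Nam and Napi\'orkowski \cite{NN}, whose paper is our starting point, reached all $\beta<1/2$ by propagating a bound on the kinetic energy of the excitations. The range $\beta<1$ was treated in \cite{BNNS}. For $\beta=1$, the leading order is due to Erd\H{o}s, Schlein and Yau \cite{ESY} and the norm approximation to Caraci, Oldenburg and Schlein \cite{COS}. All of these results require complete condensation. In \eqref{eq:informal} the number of excitations is of order $N$ and their kinetic energy is of order $N^{5/3}$.

At positive temperature most of the literature concerns equilibrium. Condensation in the Gross--Pitaevskii regime was proved in \cite{DSY,DS}, and upper bounds on the free energy which include Bogoliubov's correction were given in \cite{BDS,CD}. The Gibbs state of the mean-field gas was approximated in trace norm in \cite{DNN}, see also \cite{DNR}. In a mean-field limit near the critical point, Gibbs states and their time-dependent correlations converge to classical field theories \cite{LNR,FKSS,NZZ}. The closest published result out of equilibrium is that of Caporaletti, Deuchert and Schlein \cite{CDS}. They determine the one-body density matrix of a mean-field gas with a macroscopic thermal cloud after its release from a trap. In \eqref{eq:informal} we reach the Gross--Pitaevskii scaling, the cloud stays in contact with the condensate, and the whole many-body state is approximated.

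A heuristic count gives about $N^{1/3}$ collisions of thermal particles per unit time. We therefore do not try to follow individual wave functions. Instead we use the conservation of entropy and energy, and control the free energy of $\rho_N(t)$ up to an error $o(T)$.

\section{Main result}\label{sec:main}

Momenta range over $2\pi\Z^3$, and $\xi_p$ denotes the Fourier coefficients of a distribution $\xi$. We write $\cN$ for the number operator and set
\[
K=1-\Delta,\qquad m_p=1+p^2,\qquad n_p=\frac1{e^{m_p/T}-1},\qquad \varrho_N=\frac1N\sum_pn_p .
\]
The density $\varrho_N$ of the cloud converges to $\zeta(3/2)(\tau/4\pi)^{3/2}$. Let $f_w$ solve $-2\Delta f_w+wf_w=0$ on $\R^3$ with $f_w\to1$ at infinity. It is radial and non-decreasing, takes values in $[0,1]$, and equals $1-\mathfrak a/|x|$ for large $|x|$. The number $\mathfrak a$ is the scattering length. We put
\[
g=8\pi\mathfrak a=\int wf_w,\qquad \mu_N=2g\varrho_N .
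\]
The effective equations are the Gross--Pitaevskii equation
\begin{equation}\label{eq:GP}
i\partial_tu=(-\Delta+U+g|u|^2)u
\end{equation}
and the Bogoliubov equation
\begin{equation}\label{eq:Bog}
i\partial_t\xi=\cL(t)\xi:=(-\Delta+U+2g|u(t)|^2)\xi+g\,u(t)^2\,\overline\xi .
\end{equation}

Let $\sG$ be the Gaussian free field. This is the measure on $H^{-1}(\bT)$ under which the $\xi_p$ are independent centered complex Gaussians with $\bE|\xi_p|^2=1/m_p$. Let $|\psi\ra$ be the normalized coherent state with $a_x|\psi\ra=\sqrt N\psi(x)|\psi\ra$. For $u\in C^\infty(\bT)$ and a probability measure $\nu$ on $H^{-1}(\bT)$ we define
\begin{equation}\label{eq:Gamma}
\Gamma_N[u,\nu]=\int|\psi\ra\la\psi|\dd\nu(\xi),\qquad \psi=u+\sum_p\sqrt{\frac{m_pn_p}N}\,\xi_pe^{ip\cdot x}.
\end{equation}
At low momenta $\psi\approx u+\sqrt{T/N}\,\xi$. If $\nu$ is Gaussian, then $\Gamma_N[u,\nu]$ is a displaced quasi-free state. In particular, $\Gamma_u:=\Gamma_N[u,\sG]$ is the Gibbs state of $\dG(K)$ at temperature $T$, displaced by $\sqrt Nu$.

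\begin{theorem}[Bogoliubov dynamics at positive temperature]\label{thm:main}
Let $T=\tau N^{2/3}$ with $\tau>0$.
\begin{itemize}
\item Let $u(t)$ solve \eqref{eq:GP} with $u(0)\in C^\infty(\bT)$.
\item Let $\nu(0)$ be any probability measure which is absolutely continuous with respect to $\sG$, and let $\nu(t)$ be its image under the flow of \eqref{eq:Bog}.
\item Let $\rho_N(t)$ be given by \eqref{eq:evolution}, where $\|\rho_N(0)-\Gamma_N[u(0),\nu(0)]\|_1\to0$.
\end{itemize}
Then for every $t\ge0$,
\begin{equation}\label{eq:main}
\lim_{N\to\infty}\big\|\rho_N(t)-\Gamma_N[u(t),\nu(t)]\big\|_1=0 .
\end{equation}
\end{theorem}

The condensate fraction is asymptotically $\|u\|_2^2/(\|u\|_2^2+\varrho_N)$, so its limit can be any number in $[0,1)$. The Bogoliubov correction cannot be left out of \eqref{eq:main}. Indeed, $\|\Gamma_N[u,\nu]-\Gamma_N[u,\nu']\|_1$ converges to the total variation norm $\|\nu-\nu'\|$, by \eqref{eq:contraction} and Lemma \ref{lem:limits}(i) below. The theorem also contains a limit theorem for the fluctuations: for smooth $j$, the law of
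\[
T^{-1/2}\big(a(j)+a^*(j)-2\sqrt N\Re\la j,u(t)\ra\big)
\]
in the state $\rho_N(t)$ converges to the law of $2\Re\la j,\xi\ra$ under $\nu(t)$.

The assumption on $\rho_N(0)$ is satisfied by exact equilibrium states of the interacting gas in which the condensate is selected by a source term. Let $\nu_u$ be the Gaussian measure with formal density $\exp(-\Re\la\xi,\cL\xi\ra)$, where $\cL$ is the operator in \eqref{eq:Bog} at $u$. It is defined precisely in \eqref{eq:nu-u}.

\begin{theorem}[Equilibrium initial states]\label{thm:Gibbs}
Assume that $U\ge2+\sup_N\mu_N$. Let $u\in C^\infty(\bT)$ and $j=(-\Delta+U+g|u|^2)u$. Then the Gibbs state $\rho_N^{\rm eq}$ of $H_N-\sqrt N(a(j)+a^*(j))$ at temperature $T$ satisfies
\[
\lim_{N\to\infty}\big\|\rho_N^{\rm eq}-\Gamma_N[u,\nu_u]\big\|_1=0 .
\]
\end{theorem}

Theorem \ref{thm:main} describes the evolution of $\rho_N^{\rm eq}$ after the source is removed and $U$ is replaced by any other smooth potential. By linearity it also applies to mixtures of the states \eqref{eq:Gamma}, such as their averages over the phase. We do not obtain a rate of convergence, and we do not treat the canonical Gibbs state or the gauge-invariant interacting one.

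The proof is a relative entropy argument in the spirit of \cite{Yau}. It has three main ingredients.

The first is a lower bound on the free energy which is sharp up to $o(T)$ around an arbitrary condensate. We extract the scattering length by completing a square, as in \cite{FS,BBCO}, with a cut-off on a particle number as in \cite{NN}. We treat the low momenta with coherent states, as in \cite{Sei,LNR}. Talagrand's inequality \cite{Tal} then splits the resulting classical field into a Gaussian field and a regular shift, similarly to the variational method of \cite{BG}.

The second is a renormalized equation of motion for the field, whose error is controlled by the positive terms left over in the lower bound. Renormalized observables were used at zero temperature in \cite{BK}.

The third is the observation that the quantum and the classical free energies obey the same balance law. Together with strict convexity of the entropy, this turns weak convergence of the fluctuations into convergence in trace norm.

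Section \ref{sec:effective} deals with the effective equations. Section \ref{sec:Bog} contains the many-body estimates, and Section \ref{sec:proof} the proofs of the two theorems.

\section{Well-posedness of the effective equations}\label{sec:effective}

Adding a constant to $U$ rotates the phase of both states in \eqref{eq:main} by the same angle. From now on we may therefore assume that
\[
U_1:=U-1\ge1+\sup_N\mu_N .
\]

\begin{lemma}\label{lem:GP}
For $u(0)\in C^\infty(\bT)$, equation \eqref{eq:GP} has a unique solution $u\in C^\infty(\R\times\bT)$. Equation \eqref{eq:Bog} generates a real-linear flow which is bounded on every $H^s(\bT)$, locally uniformly in time.
\end{lemma}

The first statement is Bourgain's global well-posedness theorem for the defocusing cubic equation on $\bT$ \cite{Bou}, with $U$ as a bounded perturbation. The second holds because $\cL(t)-K$ is bounded on $H^s$.

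The conserved energy of \eqref{eq:GP} is $E(u)=\la u,Ku\ra+\cU(u)$, where
\[
\cU(u)=\int\Big(U_1|u|^2+\frac g2|u|^4\Big),\quad \cU'(u)=(U_1+g|u|^2)u,\quad E'(u)=Ku+\cU'(u).
\]
We will use the Hessian of $\cU$ and its Taylor remainder,
\begin{align*}
B_u(h)&=\int\big((U_1+2g|u|^2)|h|^2+g\Re \overline u^2h^2\big)\ge0,\\
\cB_u(h)&=\cU(u+h)-\cU(u)-2\Re\la\cU'(u),h\ra\\
&=B_u(h)+\int\Big(2g\Re\overline u|h|^2h+\frac g2|h|^4\Big).
\end{align*}
The integrand of $\cB_u$ equals $U_1|h|^2+g|uh|^2+\frac g2(2\Re\overline uh+|h|^2)^2$. Hence
\begin{equation}\label{eq:coercive}
\cB_u(h)\gtrsim\|h\|_2^2+\|h\|_3^3+\|h\|_4^4 .
\end{equation}

We write $S(\cdot|\cdot)$ for classical and quantum relative entropy. We freely use its monotonicity under channels, its lower semicontinuity and Pinsker's inequality \cite{OP}. Talagrand's inequality \cite{Tal} reads as follows. Let $X$ have independent centered complex Gaussian coordinates with variances $s_p$, and let $\xi$ be another random vector. Then there is a coupling $\xi=X+h$ such that
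\begin{equation}\label{eq:Talagrand}
\bE\sum_p|h_p|^2/s_p\le S(\text{law of }\xi\,|\,\text{law of }X).
\end{equation}

Let $B(h)=\int(\varphi_1|h|^2+\Re\varphi_2h^2)$ with $\varphi_1$ real and $\varphi_1,\varphi_2$ smooth, and let $B(\cdot,\cdot)$ be the associated symmetric real-bilinear form. Let $P_\alpha$ project on $|p|\le\alpha$ and set $B^\alpha=B(P_\alpha\cdot)$. If $S(\nu|\sG)<\infty$, we define
\[
\la B^\alpha\ra_\nu=\int B^\alpha\dd\nu-\int B^\alpha\dd\sG,\qquad \la B\ra_\nu=\lim_{\alpha\to\infty}\la B^\alpha\ra_\nu .
\]
Under $\sG$ the $H^{-3/4}$ norm has finite moments. Therefore
\begin{equation}\label{eq:B-coupling}
\la B\ra_\nu=\bE\big[2B(X,h)+B(h)\big]
\end{equation}
whenever $X\sim\sG$, $X+h\sim\nu$ and $\bE\|h\|_{H^{3/4}}^2<\infty$. By \eqref{eq:Talagrand} we can achieve $\bE\|h\|_{H^1}^2\le S(\nu|\sG)$. Thus the limit exists, and for $\alpha\ge1$,
\begin{equation}\label{eq:B-bounds}
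|\la B^\alpha\ra_\nu|+\alpha^{1/4}|\la B^\alpha\ra_\nu-\la B\ra_\nu|\lesssim1+S(\nu|\sG),\quad \la B_u^\alpha\ra_\nu\ge-CS(\nu|\sG)^{1/2}.
\end{equation}
The free energy of the classical fluctuations is
\[
I_u(\nu)=S(\nu|\sG)+\la B_u\ra_\nu .
\]
Since $\sum_pm_p^{-2}<\infty$, the form $B_u(K^{-1/2}\cdot)$ is non-negative and Hilbert--Schmidt. Hence $B_u^\alpha-\int B_u^\alpha\dd\sG$ converges in $L^2(\sG)$ to a limit $\wick{B_u}$, with uniformly bounded small exponential moments, and $\mathcal Z_u=\int e^{-\wick{B_u}}\dd\sG$ is finite (see \cite{Jan}). We set
\begin{equation}\label{eq:nu-u}
\nu_u=\mathcal Z_u^{-1}e^{-\wick{B_u}}\sG,\qquad\text{so that}\qquad I_u(\nu)=S(\nu|\nu_u)-\log\mathcal Z_u .
\end{equation}

Along a solution of \eqref{eq:GP} we write $B_t,\cB_t$ for $B_{u(t)},\cB_{u(t)}$, and $\dot B_t,\dot\cB_t$ for their time derivatives.

\begin{lemma}\label{lem:balance}
If $S(\nu(0)|\sG)<\infty$, then $S(\nu(t)|\sG)$ is locally bounded, and $I(t):=I_{u(t)}(\nu(t))$ satisfies
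\begin{equation}\label{eq:balance}
I(t)=I(0)+\int_0^t\la\dot B_s\ra_{\nu(s)}\dd s .
\end{equation}
\end{lemma}

\begin{proof}
Equation \eqref{eq:Bog} has the Hamiltonian $\la\xi,K\xi\ra+B_t(\xi)$. Replace $B_t$ by $B_t^\alpha$ and let $\nu^\alpha(t)$ be the corresponding image of $\nu(0)$. The new flow preserves Lebesgue measure on the modes $|p|\le\alpha$ and preserves $\sG$ on the other modes. Hence $S(\nu^\alpha(t)|\sG)-\int\la\xi,P_\alpha K\xi\ra\dd\nu^\alpha(t)$ is constant. The energy identity for the modes $|p|\le\alpha$ then gives
\[
S(\nu^\alpha(t)|\sG)+\la B_t^\alpha\ra_{\nu^\alpha(t)}=S(\nu(0)|\sG)+\la B_0^\alpha\ra_{\nu(0)}+\int_0^t\la\dot B_s^\alpha\ra_{\nu^\alpha(s)}\dd s .
\]
By \eqref{eq:B-bounds} and Gr\"onwall's lemma, the entropies are locally bounded, uniformly in $\alpha$.

As $\alpha\to\infty$ the flows are uniformly bounded and converge strongly on $H^{-1}$. So $\nu^\alpha(s)\to\nu(s)$ weakly, together with second moments. By the uniform estimate \eqref{eq:B-bounds}, all the brackets above converge. Lower semicontinuity of the entropy yields ``$\le$'' in \eqref{eq:balance}. Running the same argument backwards from $\nu(t)$ yields ``$\ge$''.
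\end{proof}

\section{Bogoliubov approximation}\label{sec:Bog}

We use the parameters
\[
\eps=\frac TN=\tau N^{-1/3},\quad L=\log N,\quad \Lambda=\sqrt T L^2,\quad M=\frac{NL}{\Lambda^2},\quad \delta=10^{-3}.
\]
A quantity is \emph{negligible} if it is $O(N^{-s})$ for every $s$. A state is \emph{admissible} if it has finite kinetic energy and is supported in $\{\cN\le C_0N\}$, where $C_0$ is a large fixed constant. All constants and all $o(\cdot)$ terms are uniform over admissible states, and over $u$ and the other smooth functions in bounded subsets of $C^\infty$. We represent a state by a purification $\Psi$, so all vectors may carry an auxiliary tensor factor. For a family $O_x$ of operators, $\|O\Psi\|^2$ means $\int\|O_x\Psi\|^2\dd x$.

Let $b_x=a_x/\sqrt N$, $b(j)=\int\overline{j(x)}\,b_x\dd x$ and $v(r)=N^3w(Nr)$. The interaction in $H_N$ equals $N\bV$, where
\[
\bV=\frac12\int_\bT\int_{\R^3}v(r)A_{x,r}^*A_{x,r}\dd r\dd x,\qquad A_{x,r}=b_{x+r/2}b_{x-r/2}.
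\]
With $\kappa_N=\varrho_N\int U_1-g\varrho_N^2$, we define the modulated free energy
\begin{multline}\label{eq:E-def}
\cE_u(\rho)=\eps S(\rho|\Gamma_u)+\Big\la\bV+\int(U_1-\mu_N)b^*b\Big\ra_\rho\\-\kappa_N-\cU(u)-2\Re\big\la\cU'(u),\la b\ra_\rho-u\big\ra .
\end{multline}
Up to a constant, $-\eps\log\Gamma_u$ equals $\int(b-u)^*K(b-u)$. Therefore
\begin{equation}\label{eq:E-conserved}
\cE_u(\rho)=\frac{\Tr H_N\rho-TS(\rho)}N-E(u)-2\Re\big\la E'(u),\la b\ra_\rho-u\big\ra+\text{const}_N ,
\end{equation}
where $S(\rho)$ is the von Neumann entropy. Since $\nu\mapsto\Gamma_N[u,\nu]$ is a channel, we also have
\begin{equation}\label{eq:contraction}
\|\Gamma_N[u,\nu]-\Gamma_N[u,\nu']\|_1\le\|\nu-\nu'\|,\qquad S(\Gamma_N[u,\nu]|\Gamma_u)\le S(\nu|\sG).
\end{equation}

\subsection*{The classical field of a state}
Let $P=P_\Lambda$ and decompose $\cF=\cF_<\otimes\cF_>$ accordingly. We write $\rho^<,\rho^>$ for the reduced states and $\cN_>$ for the number operator of $\cF_>$. We put
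\[
c=Pb,\qquad d=b-c,\qquad \fn=\cN_>/N,\qquad\theta=\1(\cN_>\le M).
\]
The sum $\sum_{|p|>\Lambda}n_p$ is negligible, and so is $(1-P)\varphi$ for smooth $\varphi$. We omit the negligible errors which come from exchanging $\varphi$ and $P\varphi$.

Given a state, let $\Psi(z)=\la z|\Psi\ra$ be the partial inner product with the coherent state $|z\ra\in\cF_<$, where $z\in PL^2$. For a suitably normalized Lebesgue measure, $\|\Psi(z)\|^2\dd z$ is a probability measure. Together with $\|\theta\Psi(z)\|^2\dd z$ it defines the joint law of a random field $z$ and a random variable $\theta\in\{0,1\}$. An anti-normally ordered expression in $c,c^*$ has the same expectation as its \emph{symbol}, obtained by replacing $c$ with $z$. This remains true with an additional factor $\theta$.

In the state $\Gamma_u$, the field $z-u$ has independent Gaussian Fourier coefficients with variances $s_p=(n_p+1)/N$. Let $\wick{\cdot}$ denote Wick ordering with respect to the variance $\sum_{|p|\le\Lambda}s_p$. By the commutation relations, the symbols of $c_x^*c_x$, $c_x^*c_x^2$ and $c_x^{*2}c_x^2$ are, up to negligible errors,
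\begin{equation}\label{eq:symbols}
\wick{|z|^2}+\varrho_N,\qquad\wick{|z|^2z}+2\varrho_Nz,\qquad\wick{|z|^4}+4\varrho_N\wick{|z|^2}+2\varrho_N^2 .
\end{equation}
Below, $X^{[k]}$ stands for any Wick monomial of degree $k$ in $X,\overline X$, and $h^{(l)}$ for any ordinary monomial of degree $l$ in $h,\overline h$.

\begin{lemma}\label{lem:field}
Let $S_<:=S(\rho^<|\Gamma_u^<)$ be finite. Then $z=u+X+h$, where $X$ and $h$ are functions of $z$, the $X_p$ are independent Gaussians with variances $s_p$, and
\begin{gather}
\bE\|h\|_{H^{7/8}}^2+L^{-4}\bE\|h\|_{H^1}^2\lesssim\eps S_<,\qquad\bE\|X\|_{H^{-3/4}}^2\lesssim\eps,\label{eq:h}\\
\bE\|X^{[k]}\|_{H^{-1}}^2\le L^C\eps^2\ \ (2\le k\le4),\quad\bE\Big|\int\varphi X^{[k]}\Big|^2\le L^C\eps^3\ \ (k=3,4)\label{eq:Wick}
\end{gather}
for smooth $\varphi$. Outside an event of negligible probability,
\begin{equation}\label{eq:good}
\|X\|_\infty\le N^\delta,\quad\|X\|_{H^{-1/8}}\le1,\quad\|K^{-1}X^{[k]}\|_{C^1}\le N^{-1/7}\ \ (k=1,2).
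\end{equation}
If $\rho$ is admissible, then for every $q\ge2$,
\begin{equation}\label{eq:z}
\bE\big[\|z\|_{H^{-1/8}}^q+L^{-3q}\|z\|_2^q\ \big|\ \theta\big]\le C_q .
\end{equation}
\end{lemma}

\begin{proof}
Measuring $z$ does not increase relative entropy. So \eqref{eq:Talagrand} gives a coupling with
\[
\bE\sum_pT(1-e^{-m_p/T})|h_p|^2\le\eps S_< .
\]
Since $z$ has a density, the optimal coupling is given by a function of $z$, by Brenier's theorem. For $|p|\le\Lambda$ the weight is at least a constant times $m_p^{7/8}+L^{-4}m_p$. Moreover $s_p\le\eps(1/m_p+1/T)$. This proves \eqref{eq:h}.

The $p$-th Fourier coefficient of $X^{[k]}$ vanishes for $|p|>k\Lambda$, and its variance is at most $Cs^{*k}(p)$, where $s^{*k}$ is the $k$-fold convolution. We have $s_p\lesssim L^4\eps/m_p$ and $\eps\Lambda\lesssim L^2$. Hence $s^{*2}(p)\le L^C\eps^2m_p^{-1/2}$ and $s^{*3},s^{*4}\le L^C\eps^3$, which proves \eqref{eq:Wick}.

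Next, $\bE|X(x)|^2\le L^C$ and $\bE\|X\|_{H^{-1/8}}^2\le L^CN^{-1/12}$. The pointwise variances of $K^{-1}X^{[k]}$ and of its gradient are $O(\eps)$. All moments of a Gaussian polynomial of fixed degree are comparable \cite{Jan}. So \eqref{eq:good} follows from Markov's inequality and Bernstein's inequality $\|\cdot\|_\infty\lesssim\Lambda^{3/q}\|\cdot\|_q$ with $q$ large.

Finally, the joint law of $\theta$ and the $|z_p|^2$ depends only on the distribution of the occupation numbers $k_p$. Given these, $N|z_p|^2$ has a Gamma distribution with mean $k_p+1$. Now \eqref{eq:z} follows from Minkowski's inequality, because $\sum k_p\le C_0N$, $\sum_{|p|\le\Lambda}m_p^{-1/8}\lesssim N$ and $\Lambda^3\lesssim NL^6$.
\end{proof}

For admissible states, all the polynomials in $z,X,h$ used below have moments bounded by powers of $N$. So we may assume \eqref{eq:good} and $\|z\|_2\le N^\delta$ inside expectations. When a Wick polynomial in $u+X+h$ is expanded by the binomial formula, mixed terms with $k,l\ge1$ and $3\le k+l\le4$ appear. Writing $X^{[k]}=KK^{-1}X^{[k]}$ and integrating by parts once, we get
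\begin{equation}\label{eq:mixed}
\Big|\int\varphi X^{[k]}h^{(l)}\Big|\lesssim
\begin{cases}\|X^{[k]}\|_{H^{-1}}\|h\|_{H^1},&l=1,\\ N^{-1/7}\|h\|_{H^1}^2,&l=2,\\ N^{-1/7}\|h\|_{H^1}\|h\|_4^2,&l=3.\end{cases}
\end{equation}

\subsection*{Upper bound on the free energy}
The states \eqref{eq:Gamma} lack the short-range correlations which produce the scattering length. These can be inserted at a small cost in trace norm. We use a Jastrow factor, see also \cite{CD}. Put $f(r)=f_w(Nr)$ and $\omega=1-f$, so that
\begin{equation}\label{eq:scattering}
-2\Delta(N\omega)=vf,\qquad\int vf=g .
\end{equation}

\begin{lemma}\label{lem:upper}
Assume that $\mathrm d\nu/\mathrm d\sG$ is bounded above and away from zero, and that $C_0$ is large enough. Then there are admissible states $\rho_N$ such that
\[
\|\rho_N-\Gamma_N[u,\nu]\|_1\to0,\qquad\limsup_{N\to\infty}\eps^{-1}\cE_u(\rho_N)\le I_u(\nu).
\]
\end{lemma}

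\begin{proof}
Let $\ell=N^{-3/5}$ and $f_\ell=\min\{1,f/f(\ell)\}$. By \eqref{eq:scattering},
\[
\int\big(2N|\nabla f_\ell|^2+vf_\ell^2\big)=\frac g{f(\ell)}=g+o(\eps),\quad N\!\int(1-f_\ell^2)\lesssim\ell^2,\quad N\!\int|\nabla f_\ell|\lesssim\ell .
\]
Write $\Gamma=\Gamma_N[u,\nu]$ and define
\[
F=\1(\cN\le C_0N)\prod_{i<j}f_\ell(x_i-x_j),\qquad\fz=\Tr\Gamma F^2,\qquad\rho_N=\fz^{-1}F\Gamma F .
\]

In the coherent state $|\psi\ra$ the configuration $\mathbf x$ is a Poisson process of intensity $N|\psi|^2$. Let $\bE_\psi$ be its expectation and $\fz(\psi)=\bE_\psi F^2$. Under $\nu$, the variables $\psi(x)$ have bounded moments and the fluctuations of $\|\psi\|_2^2$ have $L^q$ norms $O(\eps^{1/2})$. So the probability of $\cN>C_0N-1$ in $\Gamma$ is negligible. Using $1-\prod f_\ell^2\le\sum(1-f_\ell^2)$, we obtain in every $L^q(\nu)$ with $q<\infty$
\begin{equation}\label{eq:Poisson}
1-\fz(\psi)=O(N\ell^2)=O(N^{-1/5}),\qquad \bE_\psi\big[F(\mathbf x)^2-F(\mathbf x,x)^2\big]=O(\ell^2).
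\end{equation}
In particular $\fz\to1$, and hence $\|\rho_N-\Gamma\|_1\to0$.

Consider the entropy. Since $C^{-1}\Gamma_u\le\Gamma\le C\Gamma_u$ and the logarithm is operator monotone, $\Xi=\log\Gamma-\log\Gamma_u$ is bounded uniformly in $N$. The function $\phi(s)=-s\log s$ is concave with $\phi(0)=0$, and $\|F\|\le1$. Jensen's inequality in an eigenbasis of $F\Gamma F$ thus gives $\Tr\phi(F\Gamma F)\ge\Tr F^2\phi(\Gamma)$. With $\mathbb K=\int(b-u)^*K(b-u)$ it follows that
\[
\eps S(\rho_N|\Gamma_u)\le\fz^{-1}\Tr\Gamma\Big(F\mathbb KF-\frac{F^2\mathbb K+\mathbb KF^2}2\Big)+\eps\fz^{-1}\Re\Tr\Gamma F^2\Xi-\eps\log\fz .
\]
The last two terms add up to $\eps S(\Gamma|\Gamma_u)+o(\eps)\le\eps S(\nu|\sG)+o(\eps)$. In the first term, the quadratic part of $\mathbb K$ gives $N^{-1}|\nabla F|^2$. The linear part comes with a factor $(F(\mathbf x)-F(\mathbf x,x))^2$ and contributes $O(\ell^2)$ by \eqref{eq:Poisson}.

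Let $F_{ij}$ be $F$ evaluated without the particles $i,j$, and $x_{ij}=x_i-x_j$. Then
\begin{multline*}
N^{-1}|\nabla F|^2+\bV F^2\le N^{-2}\sum_{i<j}\big(2N|\nabla f_\ell|^2+vf_\ell^2\big)(x_{ij})F_{ij}^2\\+N^{-1}\sum_{i,j,k\text{ distinct}}|\nabla f_\ell(x_{ij})||\nabla f_\ell(x_{ik})| .
\end{multline*}
By the Poisson formula for such sums and Young's inequality, its expectation is at most $(g/2+o(\eps))\|\psi\|_4^4\,\fz(\psi)+C\ell^2\|\psi\|_6^6$. By \eqref{eq:Poisson}, the expectations of $Fb_x^*b_xF$ and $Fb_xF$ in $|\psi\ra$ are $|\psi(x)|^2\fz(\psi)$ and $\psi(x)\fz(\psi)$, up to $O(\ell^2)$ in $L^1(\nu)$. Altogether,
\begin{gather*}
\cE_u(\rho_N)\le\eps S(\nu|\sG)+\fz^{-1}\int\fz(\psi)\,\mathcal G(\psi)\dd\nu+o(\eps),\\
\mathcal G(\psi)=\cU(\psi)-\mu_N\|\psi\|_2^2-\kappa_N-\cU(u)-2\Re\la\cU'(u),\psi-u\ra .
\end{gather*}

The first three terms of $\mathcal G$ form the Wick ordering of $\cU(\psi)$ with respect to the variance $\varrho_N$, which is the variance of $\psi(x)$ under $\sG$. So $\mathcal G$ is the Wick ordering of $\cB_u(\psi-u)$. The bounds \eqref{eq:Wick} also apply to $\psi-u$, since its Fourier coefficients have variances $n_p/N$. Thus the cubic and quartic parts of $\mathcal G$ are $o(\eps)$ in $L^2(\sG)$. The quadratic part divided by $\eps$ converges to $\wick{B_u}$ in $L^2(\sG)$, because $1\ge m_pn_p/T\to1$ for each $p$. With \eqref{eq:Poisson}, this proves the lemma.
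\end{proof}

\subsection*{Lower bound on the free energy}
The following estimate controls the pairs of particles with high momenta. We set $d_p=0$ for $|p|\le\Lambda$.

\begin{lemma}\label{lem:pairs}
For vectors $\Phi_k$ with $|k|\le2\Lambda$ and numbers $\kappa(k,p)$,
\begin{multline*}
\sum_p\Big\|\sum_k\kappa(k,p)d_{k-p}^*\Phi_k\Big\|^2\le\frac1N\Big(\sup_k\sum_p|\kappa(k,p)|^2\Big)\sum_k\|\Phi_k\|^2\\+C\Lambda^3\|\kappa\|_\infty^2\sum_k\|\fn^{1/2}\Phi_k\|^2 .
\end{multline*}
\end{lemma}

\begin{proof}
Expand the square and normal order. The commutator gives the first term. The remainder is at most $\|\kappa\|_\infty^2\sum_{k,k',p}\|d_{k'-p}\Phi_k\|\|d_{k-p}\Phi_{k'}\|$, and the Cauchy--Schwarz inequality gives the second term.
\end{proof}

We measure the deviation of a vector from the expected short-range structure by
\[
Q[\Psi]=\iint v(r)\|R_{x,r}\Psi\|^2\dd r\dd x,\quad R_{x,r}=A_{x,r}-f(r)\Theta_x,\quad\Theta_x=\theta c_x^2 .
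\]
We also introduce the norm
\[
\tn\Psi^2=Q[\Psi]+\Lambda^2\|\fn^{1/2}\Psi\|^2+\eps\|c^2\Psi\|^2+\eps\|\Psi\|^2
\]
and, for an admissible state, the quantity
\[
\cD=\eps+\eps S_<+\bE\,\theta\cB_u(h)+Q[\Psi]+\Lambda^2\la\fn\ra .
\]

\begin{lemma}\label{lem:lower}
For every admissible state,
\begin{equation}\label{eq:lower}
\cE_u(\rho)\ge\eps S_<+\bE\,\theta\big(2B_u(X,h)+\cB_u(h)\big)+\frac12Q[\Psi]+\frac{\Lambda^2}4\la\fn\ra-o(\cD).
\end{equation}
Moreover,
\begin{equation}\label{eq:consequences}
\cD\le8\cE_u(\rho)+C\eps,\quad\bE(1-\theta)\big(1+\|h\|_{H^{1/2}}^3\big)=o(\cD),\quad\tn\Psi^2\lesssim N^{4\delta}\cD .
\end{equation}
\end{lemma}

\begin{proof}
We begin with the last two bounds. By Markov's inequality, $\bP(\theta=0)\le\cD/L$. Interpolation gives $\|h\|_{H^{1/2}}^3\le\|h\|_{H^{-1/8}}^{9/8}\|h\|_{H^{7/8}}^{15/8}$. By H\"older's inequality and \eqref{eq:h}, \eqref{eq:good}, \eqref{eq:z},
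\[
\bE(1-\theta)\|h\|_{H^{1/2}}^3\lesssim(\cD/L)^{1/16}\cD^{15/16}=o(\cD).
\]
Next, $\|c^2\Psi\|^2\le\bE\|z\|_4^4\le\bE\|z\|_2^2\|z\|_\infty^2$, and
\begin{equation}\label{eq:h-infty}
\bE\|h\|_\infty^2\lesssim\Lambda\,\bE\|h\|_{H^1}^2\lesssim\Lambda L^4\cD .
\end{equation}
Since $\eps\Lambda\lesssim L^2$, this gives the bound on $\tn\Psi$.

We turn to \eqref{eq:lower}. Since $\Gamma_u$ is a product state, $S(\rho|\Gamma_u)\ge S_<+S(\rho^>|\Gamma_u^>)$. Apply the Gibbs variational principle on $\cF_>$ with the dispersion $\Lambda|p|/4$. The logarithm of its partition function is negligible because $\Lambda^2/T=L^4$. Up to a negligible error we get
\begin{equation}\label{eq:high-entropy}
\eps S(\rho^>|\Gamma_u^>)\ge\sum_{|p|>\Lambda}e(p)\|d_p\Psi\|^2+\frac{\Lambda^2}4\la\fn\ra,\qquad e(p)=p^2-\frac{\Lambda|p|}2 .
\end{equation}
Since $U_1\ge\mu_N$ and $\la\fn\ra^{1/2}\lesssim\eps^{1/2}\cD$, we also have
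\begin{equation}\label{eq:external}
\Big\la\int(U_1-\mu_N)b^*b\Big\ra\ge\Big\la\theta\int(U_1-\mu_N)c^*c\Big\ra-o(\cD).
\end{equation}
In the interaction we complete the square:
\begin{equation}\label{eq:square}
\la\bV\ra=\frac12Q[\Psi]+\Re\iint vf\,\la\Theta_x\Psi,A_{x,r}\Psi\ra\dd r\dd x-\frac12\Big(\int vf^2\Big)\|\Theta\Psi\|^2 .
\end{equation}
Let $W=\widehat{vf}$ be the Fourier transform on $\R^3$. It is real and even, and $|W(p)-g|\lesssim p^2/N^2$. In the middle term of \eqref{eq:square}, the product $b_pb_q$ carries the coefficient $W((p-q)/2)$, and $|p+q|\le2\Lambda$. We insert $b=c+d$ and treat the three resulting terms.

\medskip\noindent$\boxed{cc}$ If one of $p,q$ is at most $\Lambda$ in length, the other is at most $3\Lambda$. By the Cauchy--Schwarz inequality in $p$, replacing $W$ by $g$ in these terms costs at most
\begin{equation}\label{eq:W-g}
C(\Lambda/N)^2\Lambda^{3/2}\|\Theta\Psi\|\|\Psi\|\le L^CN^{-5/6}\|\Theta\Psi\|\|\Psi\| .
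\end{equation}
After this replacement the $cc$ term equals $g\|\Theta\Psi\|^2$.

\medskip\noindent$\boxed{cd}$ Let $y(x)$ be the symbol of $c_x^*c_x^2$. After the same replacement, this term equals
\[
2g\Re\int\la\theta c_x^*c_x^2\Psi,d_x\Psi\ra\dd x=2g\Re\int\la\theta\Psi(z),d(y)\Psi(z)\ra\dd z .
\]
The last integrand is at most $\|y\|_2\|\theta\Psi(z)\|\,\|\1(\cN_>\le M+1)\fn^{1/2}\Psi(z)\|$. By \eqref{eq:good}, $\|y\|_2\lesssim N^{3\delta}+\|h\|_4^2\|h\|_\infty$. Using \eqref{eq:coercive}, \eqref{eq:h-infty} and $\Lambda M/N=L/\Lambda$, we bound the term by a constant times
\[
N^{3\delta}\la\fn\ra^{1/2}+(M/N)^{1/2}\big(\bE\,\theta\|h\|_4^4\big)^{1/2}\big(\bE\|h\|_\infty^2\big)^{1/2}=o(\cD).
\]

\medskip\noindent$\boxed{dd}$ Write $\Theta_x=\sum_k\Theta_ke^{ik\cdot x}$. We combine this term with the kinetic energy from \eqref{eq:high-entropy}:
\begin{multline*}
\sum_{|p|>\Lambda}\Big(e(p)\|d_p\Psi\|^2+\Re\sum_kW(p-k/2)\la d_{k-p}^*\Theta_k\Psi,d_p\Psi\ra\Big)\\
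\ge-\sum_{|p|>\Lambda}\frac1{4e(p)}\Big\|\sum_kW(p-k/2)d_{k-p}^*\Theta_k\Psi\Big\|^2 .
\end{multline*}
We claim that for $|k|\le2\Lambda$,
\begin{equation}\label{eq:Riemann}
\sum_{|p|>\Lambda}\frac{W(p-k/2)^2}{e(p)}\le\int_{\R^3}\frac{W(p)^2}{p^2}\frac{\mathrm dp}{(2\pi)^3}+C\Lambda L=2N\int vf\omega+C\Lambda L .
\end{equation}
Indeed, $W$ and $N\nabla W$ are bounded, and by Parseval's identity their squares sum to $O(N^3)$ over any translate of the lattice. Hence replacing $1/e(p)\le p^{-2}+\Lambda|p|^{-3}$ by $p^{-2}$ costs $O(\Lambda L)$. Also, $s\mapsto\sum_{|p|>\Lambda}W(p-s)^2/p^2$ has a bounded gradient. Its value at $k/2$ is thus within $O(\Lambda)$ of its average over the lattice cell at the origin. That average is at most the integral in \eqref{eq:Riemann} plus $O(L)$. The equality in \eqref{eq:Riemann} follows from \eqref{eq:scattering}.

Now apply Lemma \ref{lem:pairs}, using $\fn\le M/N$ on the range of $\theta$. The $dd$ term and the kinetic energy together are at least
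\[
-\Big(\frac12\int vf\omega+\frac{C\Lambda L}N+\frac{C\Lambda M}N\Big)\|\Theta\Psi\|^2=-\Big(\frac12\int vf\omega+o(\eps)\Big)\|\Theta\Psi\|^2 .
\]

\medskip
We have $\int vf^2+\int vf\omega=g$, so the total coefficient of $\|\Theta\Psi\|^2$ is $g/2-o(\eps)$. By \eqref{eq:symbols} and the choice of $\mu_N$,
\begin{equation}\label{eq:classical}
\frac g2\|\Theta\Psi\|^2+\Big\la\theta\int(U_1-\mu_N)c^*c\Big\ra=\bE\,\theta\big(\wick{\cU(z)}+\kappa_N\big)
\end{equation}
up to a negligible error. We expand
\[
\wick{\cU(z)}=\cU(u)+2\Re\la\cU'(u),z-u\ra+2B_u(X,h)+\cB_u(h)+\mathcal Y_0+\mathcal Y_1 .
\]
Here $\mathcal Y_1$ collects the terms \eqref{eq:mixed}, so that $\bE\,\theta|\mathcal Y_1|=o(\cD)$. The term $\mathcal Y_0$ collects the Wick monomials of degree at least two in $X$ alone. It has mean zero, so $|\bE\,\theta\mathcal Y_0|\le L^C\eps\,\bP(\theta=0)^{1/2}=o(\cD)$ by \eqref{eq:Wick}. In the constant and linear terms we can replace $\theta$ by $1$ at a cost $O(\bP(\theta=0))$, by \eqref{eq:z}. They then cancel the last three terms of \eqref{eq:E-def}.

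By \eqref{eq:h}, $\bE|B_u(X,h)|\lesssim(\eps\cD)^{1/2}$. Thus \eqref{eq:classical} also shows that $\|\Theta\Psi\|^2\lesssim1+\cD$, and the errors $o(\eps)(1+\|\Theta\Psi\|^2)$ are $o(\cD)$. Together with \eqref{eq:high-entropy}--\eqref{eq:square}, this proves \eqref{eq:lower}. Finally, \eqref{eq:lower} implies $\cE_u(\rho)\ge\cD/4-C(\eps\cD)^{1/2}-o(\cD)$, which gives the first bound in \eqref{eq:consequences}.
\end{proof}

For a sequence of states and a fixed $u$, we write $\rho_N\rightsquigarrow\nu$ if the finite-dimensional distributions of the Fourier coefficients of $\eps^{-1/2}(z-u)$ converge to those of $\nu$. This property is stable under perturbations which vanish in trace norm.

\begin{lemma}\label{lem:limits}
{\rm(i)} For every $\nu$ we have $\Gamma_N[u,\nu]\rightsquigarrow\nu$.

{\rm(ii)} If $\rho_N\rightsquigarrow\nu$, then $\liminf S(\rho_N^<|\Gamma_u^<)\ge S(\nu|\sG)$.

{\rm(iii)} Assume in addition that the $\rho_N$ are admissible and that $\cD=O(\eps)$. Let $\cB\ge0$ be a sum of terms $\Re\int\varphi h^{(l)}$ with $\varphi$ smooth and $2\le l\le4$, and let $B$ be its quadratic part. Then
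\[
\liminf\eps^{-1}\bE\,\theta\big(2B(X,h)+\cB(h)\big)\ge\la B\ra_\nu .
\]
\end{lemma}

\begin{proof}
In the state $|\psi\ra$ we have $z_p=\psi_p$ plus a Gaussian of variance $1/N\ll\eps$. This gives (i). For (ii), use monotonicity of the relative entropy to restrict to the variables $z_p$ with $|p|\le\alpha$. Then use joint lower semicontinuity, and let $\alpha\to\infty$.

For (iii), the pair $\eps^{-1/2}(X,h)$ is tight in $H^{-4/5}\times H^{4/5}$ by \eqref{eq:h}. Any limit in law $(X_\infty,h_\infty)$ is a coupling as in \eqref{eq:B-coupling}. Moreover $\theta\to1$ in probability. The variables $\eps^{-1}B(X,h)$ are bounded in $L^{3/2}$, since $X$ is Gaussian. Hence their contribution converges to $2\bE B(X_\infty,h_\infty)$. Since $H^{4/5}\subset L^4$ and $\cB\ge0$, Fatou's lemma bounds the other contribution from below by $\bE B(h_\infty)$.
\end{proof}

\subsection*{The equation of motion}
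The commutator of $b(j)$ with $H_N$ contains the singular potential. We now show that after a small cubic correction of $b(j)$, it can be replaced by
\[
G(j)=b\big((-\Delta+U-\mu_N)j\big)+g\int\overline{j(x)}\,c_x^*c_x^2\dd x .
\]
By \eqref{eq:symbols}, $G(j)$ has the symbol $\la j,\wick{E'(z)}\ra$, up to negligible errors. We write $\|\Psi\|_\bV=\|(1+\bV)^{1/2}\Psi\|$.

\begin{lemma}\label{lem:motion}
Let $j=Pj$ lie in a bounded subset of $C^\infty$. There is an operator $D=D(j)$, antilinear in $j$, such that for all $\Phi,\Psi$ supported in $\{\cN\le2C_0N\}$,
\begin{gather}
\big|\big\la\Phi,\big([b(j)-D,H_N]-G(j)\big)\Psi\big\ra\big|\lesssim N^{-1/40}\,\tn\Phi\,\tn\Psi,\label{eq:motion}\\
\|D\Psi\|_\bV+\|D^*\Psi\|_\bV\lesssim N^{-1/5}\,\tn\Psi .\label{eq:D}
\end{gather}
\end{lemma}

\begin{proof}
Normalize $\tn\Phi=\tn\Psi=1$. We write $\preceq$ for inequalities up to powers of $L$. Then $\Lambda\preceq N^{1/3}$ and $M/N\preceq N^{-2/3}$, and both vectors satisfy
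\begin{equation}\label{eq:sizes}
\|\Psi\|_\bV+\|c^2\Psi\|\preceq N^{1/6},\quad\|(\fn+N^{-1})^{1/2}\Psi\|\preceq N^{-1/3},\quad\|\fn^{1/2}\Theta\Psi\|\preceq N^{-1/6}.
\end{equation}

Let $\Lambda'=N^{2/5}$, and let $\chi\in C_c^\infty(\R^3)$ be real, radial and equal to one on the unit ball. Define $v_0$ and $\eta$ by
\[
\widehat v_0(p)=\chi(p/\Lambda')W(p),\qquad\widehat\eta(p)=\frac{W(p)-\widehat v_0(p)}{2p^2}.
\]
Then $-2\Delta\eta=vf-v_0$, $\|\eta-N\omega\|_\infty\lesssim\Lambda'$ and $\|\widehat\eta\|_\infty\lesssim\Lambda'^{-2}$. Over any translate of the lattice, $\sum|\widehat\eta|^2\lesssim1/\Lambda'$ and $\sum|\widehat v_0|^2\lesssim\Lambda'^3$. Integration by parts in $p$ gives $|\eta(r)|\le C_sN(\Lambda'|r|)^{-s}$ for every $s\ge0$.

For an even function $\kappa$ on $\R^3$, let $A_x[\kappa]=\int\kappa(r)A_{x,r}\dd r$. Put $J_x=j(x)c_x=\sum_{|k|\le2\Lambda}J_ke^{ik\cdot x}$, so that $\|J\Phi\|\lesssim\|\Phi\|$. We define
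\[
D=\int J_x^*A_x[\eta]\dd x=\sum_{k,p}\widehat\eta(p-k/2)J_k^*d_pd_{k-p}.
\]
Only high momenta are annihilated, because $\Lambda'\gg\Lambda$. We can also write $D=\int Y_x^*b_x\dd x=\int b_x^*\widetilde Y_x\dd x$, where
\[
Y_x=\sum_{k,q}\widehat\eta(q-k/2)e^{i(k-q)\cdot x}d_q^*J_k,\qquad\widetilde Y=P\big(\overline j\,A[\eta]\big).
\]
For any vector $\Omega$ with $O(N)$ particles and any $x$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:DY}
\begin{gathered}
\|D\Omega\|+\|D^*\Omega\|\lesssim N^{-1/5}\|(\fn+N^{-1})\Omega\|,\\
\|Y_x\Omega\|\preceq N^{3/10}\|(\fn+N^{-1})^{1/2}\Omega\|,\qquad\|\widetilde Y_x\Omega\|\preceq N^{3/10}\|\fn\Omega\| .
\end{gathered}
\end{equation}
Here $N^{3/10}$ stands for $\Lambda^{3/2}\Lambda'^{-1/2}$.

To prove \eqref{eq:D}, commute $A_{x,r}$ through $D$ or $D^*$. In the term without contractions we insert $A=R+f\Theta$ and obtain $O(N^{-1/5})$ from \eqref{eq:sizes} and \eqref{eq:DY}. A single contraction produces $N^{-1}\widetilde Yb$ or $N^{-1}Yb$, which contributes $\preceq N^{-1}$. The double contraction with $D^*$ produces $2N^{-2}\eta J$, periodized in $r$, which contributes $\preceq N^{-5/6}$.

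We now prove \eqref{eq:motion}. The symbol $\approx$ means that the matrix elements between $\Phi$ and $\Psi$ differ by $\preceq N^{-1/30}$.

\medskip\noindent$\boxed{\text{The commutator with }b(j)}$ We have
\[
[b(j),N\bV]=\iint v(r)\overline{j(x+r/2)}\,b^*_{x-r/2}A_{x,r}\dd r\dd x\approx\int J_x^*A_x[v]\dd x .
\]
Indeed, the part with $d^*$ is bounded by $C\|\fn^{1/2}\Phi\|\|\Psi\|_\bV\preceq N^{-1/6}$. Removing the translations by $r/2$ from $\overline j\,c^*$ costs $C(\Lambda/N)\|\Phi\|\|\Psi\|_\bV\preceq N^{-1/3}$. It remains to show that
\begin{equation}\label{eq:goal}
[D,H_N]\approx\int J_x^*A_x[v]\dd x-g\int J_x^*c_x^2\dd x .
\end{equation}

\medskip\noindent$\boxed{\text{One-body terms}}$ Expand $U_1-\mu_N$ in a Fourier series. The modes above $\Lambda$ are negligible. The commutator of $D$ with any other mode has the same form as $D$, with shifted momenta, and obeys \eqref{eq:DY}. Hence $[D,\dG(U_1-\mu_N)]\approx0$.

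Since $m_p+m_{k-p}=2|p-k/2|^2+2+k^2/2$, we have
\[
[D,\dG(K)]=\int J_x^*A_x[vf-v_0]\dd x+\int\widetilde J_x^*A_x[\eta]\dd x,\quad\widetilde J=(2-\Delta/2)J-jKc .
\]
Insert $b=c+d$ in $A[v_0]$. In the $cc$ and $cd$ terms we replace $\widehat v_0$ by $g$ as in \eqref{eq:W-g}, with an error $\preceq N^{-1/2}$. The $cc$ term becomes $g\int J_x^*c_x^2\dd x$. The $cd$ term is at most $C\|c^*c\,\Phi\|\|\fn^{1/2}\Psi\|\preceq N^{-1/6}$, because $[c_x,c_x^*]\preceq1$. By Lemma \ref{lem:pairs}, the $dd$ term is at most
\[
C\|\fn^{1/2}\Psi\|\Big(N^{-1/2}\Lambda'^{3/2}\|\Phi\|+\Lambda^{3/2}\|\fn^{1/2}\Phi\|\Big)\preceq N^{-1/15}.
\]
The same bound holds for the term with $\widetilde J$, since $\Lambda^{-2}\widetilde J$ and $\Lambda^2\widehat\eta$ satisfy the bounds used for $J$ and $\widehat v_0$. Thus
\begin{equation}\label{eq:one-body}
[D,H_N-N\bV]\approx\int J_x^*A_x[vf]\dd x-g\int J_x^*c_x^2\dd x .
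\end{equation}

\medskip\noindent$\boxed{\text{Interaction}}$ Let $v^{\rm per}$ be the periodization of $v$. Then $[D,N\bV]=T_1+2T_2-T_3$, where
\begin{gather*}
T_1=\frac1N\int J_x^*A_x[\eta v^{\rm per}]\dd x,\qquad T_2=\iint v^{\rm per}(x-y)\,b_y^*Y_x^*b_xb_y\dd x\dd y,\\
T_3=\iint v^{\rm per}(x-y)\,b_x^*b_y^*\widetilde Y_xb_y\dd x\dd y .
\end{gather*}
In $T_1$ the periodic images are negligible, by the decay of $\eta$. Replacing $\eta/N$ by $\omega$ costs $C(\Lambda'/N)\|\Phi\|\|\Psi\|_\bV\preceq N^{-4/15}$. So $T_1\approx\int J_x^*A_x[v\omega]\dd x$.

In $T_2$ and $T_3$ we decompose the pair $b_xb_y$, or its adjoint, using $A=R+f\Theta$. By \eqref{eq:DY} and $Q\le1$, the parts with $R$ are $\preceq N^{3/10}N^{-1/3}=N^{-1/30}$.

In the part of $T_3$ with $\Theta^*$, only the component of $\Psi$ with $\cN_>\le M+3$ contributes. So this part is
\[
\preceq\|\Theta\Phi\|\,N^{3/10}(M/N)^{1/2}\|\fn^{1/2}\Psi\|\preceq N^{-1/5}.
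\]
The part of $T_2$ with $\Theta$ is a sum over $k,k',q$ of the terms
\[
\widehat\eta(q-k/2)\,\la b_{q+k'-k}J_k\Phi,d_q\Theta_{k'}\Psi\ra
\]
with bounded coefficients. Here $|q+k'-k|\ge\Lambda'-5\Lambda>\Lambda$. So this part is at most
\[
C\Lambda'^{-2}\Lambda^3\|\fn^{1/2}\Phi\|\|\fn^{1/2}\Theta\Psi\|\preceq N^{-3/10}.
\]
Thus $[D,N\bV]\approx\int J_x^*A_x[v\omega]\dd x$. Since $f+\omega=1$, adding \eqref{eq:one-body} gives \eqref{eq:goal}.
\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The evolution \eqref{eq:evolution} preserves the trace norm, and the Bogoliubov flow preserves the total variation norm. By \eqref{eq:contraction} and density, we may assume that $\mathrm d\nu(0)/\mathrm d\sG$ is bounded above and away from zero. We may then take $\rho_N(0)$ to be the state from Lemma \ref{lem:upper}. The states $\rho_N(s)$ remain admissible.

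Fix $t>0$. For $0\le s\le t$ we apply Section \ref{sec:Bog} to $\rho_N(s)$ and $u(s)$, and write $\cE(s)=\cE_{u(s)}(\rho_N(s))$. Smooth test functions $j$ are replaced by $Pj$. For a time-dependent operator we put $O^\bullet=\partial_sO-i[O,H_N]$, so that $\partial_s\la O\ra=\la O^\bullet\ra$. With $\zeta=z-u$ we have
\begin{equation}\label{eq:Upsilon}
\wick{E'(z)}=E'(u)+\cL\zeta+\Upsilon,\qquad\Upsilon=g\,\wick{\big(2u|\zeta|^2+\overline u\zeta^2+|\zeta|^2\zeta\big)} .
\end{equation}
The operator $\cL$ is symmetric for the real inner product $\Re\la\cdot,\cdot\ra$.

\medskip\noindent{\bf Step 1. The relative entropy stays bounded.}
Let $j=E'(u)=i\partial_su$. In \eqref{eq:E-conserved} the quantum energy, the entropy and $E(u)$ are conserved. Hence
\[
\cE(s)=\text{const}-2\Re\big(\la b(j)\ra-\la j,u\ra\big).
\]
Let $\widetilde\cE(s)$ be the same expression with $b(j)-D(j)$ in place of $b(j)$. By \eqref{eq:D} and \eqref{eq:consequences}, both $\la D(j)\ra$ and $\la D(\partial_sj)\ra$ are $O(N^{-1/5+2\delta}\cD^{1/2})=o(\cD)$. In particular $\widetilde\cE=\cE+o(\cD)$. By \eqref{eq:motion} and \eqref{eq:Upsilon},
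\[
\partial_s\widetilde\cE=-2\,\bE\Re\big(\la\partial_sj,\zeta\ra-\la\partial_su,\cL\zeta+\Upsilon\ra\big)+o(\cD).
\]
Since $\partial_sj=\cL\partial_su$, the terms linear in $\zeta$ cancel. The remaining term is $2\Re\la\partial_su,\Upsilon\ra=\wick{\dot\cB_s(\zeta)}$.

Insert $\zeta=X+h$. The terms in $X$ alone have mean zero, and the mixed cubic terms are $o(\cD)$ by \eqref{eq:mixed}. In the other terms we may insert $\theta$, by \eqref{eq:good} and \eqref{eq:consequences}. Thus
\begin{equation}\label{eq:derivative}
\partial_s\widetilde\cE=\bE\,\theta\big(2\dot B_s(X,h)+\dot\cB_s(h)\big)+o(\cD).
\end{equation}
By \eqref{eq:coercive}, there is a constant $C_1$ such that $|\dot\cB_s|\le C_1\cB_s$ on $[0,t]$. Therefore $|\partial_s\widetilde\cE|\lesssim\cD\lesssim\widetilde\cE+C\eps$. Gr\"onwall's lemma and Lemma \ref{lem:upper} give
\begin{equation}\label{eq:apriori}
\cD\lesssim\eps,\qquad\tn\Psi\lesssim N^{2\delta}\eps^{1/2},\qquad\|\Psi\|_\bV\lesssim N^{2\delta},
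\end{equation}
uniformly for $0\le s\le t$.

\medskip\noindent{\bf Step 2. The fluctuations follow the Bogoliubov equation.}
We claim that
\begin{equation}\label{eq:weak}
\rho_N(s)\rightsquigarrow\nu(s)\qquad\text{for all }0\le s\le t .
\end{equation}
Now let $j$ be any smooth solution of $\partial_sj=-\cL(ij)$. Then $\Re\la j,\xi\ra$ is constant along the solutions of \eqref{eq:Bog}. Define
\[
Z=\eps^{-1/2}\big(b(j)+b^*(j)-2\Re\la j,u\ra\big),\qquad\cW=e^{iZ}.
\]
The symbol of $\cW$ is $e^{\|j\|_2^2/2T}\exp(2i\eps^{-1/2}\Re\la j,\zeta\ra)$. At $s=0$ its expectation converges to $\int e^{2i\Re\la j(0),\xi\ra}\dd\nu(0)$, directly from \eqref{eq:Gamma}. The value of $j$ at any one time can be chosen freely. So \eqref{eq:weak} follows if $\la\cW\ra$ is constant in $s$ up to $o(1)$.

We have $\cW^*b\,\cW=b+i\lambda j$, where $\lambda=N^{-1}\eps^{-1/2}$ and $N\lambda^2=1/T$. Expanding $\cW^*H_N\cW$ in $\lambda$, we find
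\begin{equation}\label{eq:W-dot}
\cW^\bullet=\cW(iZ^\bullet+\mathcal R),\quad\eps^{1/2}|\la\Omega,Z^\bullet\Omega'\ra|+T|\la\Omega,\mathcal R\Omega'\ra|\lesssim\|\Omega\|_\bV\|\Omega'\|_\bV
\end{equation}
for vectors with $O(N)$ particles. The operators which follow $\cW$ in the expectations below change $\cN$ by at most three. So these expectations only involve $\Phi=\1(\cN\le2C_0N)\cW^*\Psi$. The operator $\cW$ commutes with $\fn$ and $\theta$, and $\lambda\ll\eps^{1/2}$. Hence $\Phi$ satisfies the same bounds as $\Psi$ in \eqref{eq:apriori}.

Apply Lemma \ref{lem:motion} to $(\Phi,\Psi)$ and to $(\Psi,\Phi)$. With $\widetilde D=\eps^{-1/2}(D(j)+D(j)^*)$ we obtain
\[
\partial_s\la\cW\ra=i\la\cW\mathcal P\ra+i\la\cW\widetilde D^\bullet\ra+o(1),\qquad\mathcal P=\partial_sZ-i\eps^{-1/2}\big(G(j)-G(j)^*\big).
\]
Next, $\la\cW\widetilde D^\bullet\ra=\partial_s\la\cW\widetilde D\ra-\la\cW^\bullet\widetilde D\ra$. By \eqref{eq:D}, \eqref{eq:apriori} and \eqref{eq:W-dot},
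\[
|\la\cW\widetilde D\ra|\lesssim N^{-1/5+2\delta},\qquad|\la\cW^\bullet\widetilde D\ra|\lesssim\eps^{-1/2}N^{-1/5+4\delta}=o(1).
\]
So the term with $\widetilde D^\bullet$ is $o(1)$ after integration in time.

By \eqref{eq:Upsilon} and the equations for $u$ and $j$, the symbol of $\mathcal P$ is $\mathcal P(z,\overline z)=2\eps^{-1/2}\Im\la j,\Upsilon\ra$. Anti-normal ordering shows that the symbol of $\cW\mathcal P$ is the symbol of $\cW$ times $\mathcal P(z-i\lambda j,\overline z)$. By \eqref{eq:z}, the shift of the argument changes the expectation by at most $L^C\eps^{-1/2}\lambda=L^C/T$. Lemma \ref{lem:field}, \eqref{eq:mixed}, \eqref{eq:consequences} and \eqref{eq:apriori} give $\bE|\la j,\Upsilon\ra|\le L^C\eps$. Hence $\la\cW\mathcal P\ra=o(1)$, and \eqref{eq:weak} is proved.

\medskip\noindent{\bf Step 3. The relative entropy converges.}
By \eqref{eq:lower}, \eqref{eq:derivative} and \eqref{eq:apriori},
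\[
\frac{\partial_s\widetilde\cE-C_1\widetilde\cE}\eps\le-C_1S_<-\frac1\eps\,\bE\,\theta\big(2B(X,h)+\cB(h)\big)+o(1),
\]
where $\cB=C_1\cB_s-\dot\cB_s\ge0$ and $B=C_1B_s-\dot B_s$. By \eqref{eq:weak} and Lemma \ref{lem:limits}, the upper limit of the right side is at most $\la\dot B_s\ra_{\nu(s)}-C_1I(s)$. By Lemma \ref{lem:balance}, this equals $I'(s)-C_1I(s)$ for almost every $s$.

The left side is bounded uniformly in $N$ and $s$. We multiply by $e^{-C_1s}$, integrate, and use Fatou's lemma. With Lemma \ref{lem:upper} at time zero, we get
\[
\limsup_{N\to\infty}\eps^{-1}\cE(t)\le I(t)=S(\nu(t)|\sG)+\la B_t\ra_{\nu(t)} .
\]
Using \eqref{eq:lower} and Lemma \ref{lem:limits}(iii) once more, we conclude that
\begin{equation}\label{eq:sharp}
\limsup_{N\to\infty}S\big(\rho_N(t)^<\,|\,\Gamma_{u(t)}^<\big)\le S(\nu(t)|\sG).
\end{equation}

\medskip\noindent{\bf Step 4. Convergence in trace norm.}
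Write $u=u(t)$, $\nu=\nu(t)$, $\rho=\rho_N(t)$ and $\sigma=\Gamma_N[u,\nu]$. By \eqref{eq:contraction}, the state $\sigma$ also satisfies \eqref{eq:sharp}. The midpoint $\overline\rho=(\rho+\sigma)/2$ satisfies $\overline\rho\rightsquigarrow\nu$, so Lemma \ref{lem:limits}(ii) applies to it. Therefore
\[
S(\rho^<|\overline\rho^<)+S(\sigma^<|\overline\rho^<)=S(\rho^<|\Gamma_u^<)+S(\sigma^<|\Gamma_u^<)-2S(\overline\rho^<|\Gamma_u^<)\longrightarrow0 .
\]
Pinsker's inequality gives $\|\rho^<-\sigma^<\|_1\to0$.

It remains to consider the high momenta. By \eqref{eq:apriori}, $\Tr\rho\,\cN_>\lesssim N\eps/\Lambda^2=L^{-4}$. The event $\cN_>\ne0$ has negligible probability in $\Gamma_u$, and $S(\sigma|\Gamma_u)$ is bounded. So its probability in $\sigma$ also tends to zero. Thus, up to $o(1)$ in trace norm, $\rho$ and $\sigma$ are the tensor products of $\rho^<$ and $\sigma^<$ with the vacuum of $\cF_>$. This proves \eqref{eq:main}.
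\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Gibbs}]
By \eqref{eq:E-conserved}, every admissible state satisfies
\begin{equation}\label{eq:variational}
\cE_u(\rho)-\cE_u(\rho_N^{\rm eq})=\eps S(\rho|\rho_N^{\rm eq}).
\end{equation}
Consider first admissible states with $\cE_u(\rho_N)\le C\eps$. Then $\cD=O(\eps)$ by Lemma \ref{lem:lower}. By \eqref{eq:h}, every subsequence has a further subsequence with $\rho_N\rightsquigarrow\nu$ for some $\nu$. Lemmas \ref{lem:lower} and \ref{lem:limits}, together with \eqref{eq:nu-u}, therefore show that
\begin{equation}\label{eq:inf}
\inf_{\rho\text{ admissible}}\cE_u(\rho)\ge-\eps\log\mathcal Z_u-o(\eps).
\end{equation}

We now extend this bound to $\rho_N^{\rm eq}$. Take smooth functions $\chi_1,\chi_2$ of $\cN/N$ with $\chi_1^2+\chi_2^2=1$, supported in $[0,C_0]$ and $[C_0/2,\infty)$ respectively. Write $\sum_i\chi_i\rho_N^{\rm eq}\chi_i=(1-s)\rho_1+s\rho_2$ with the corresponding normalized states. This operation preserves the expectation of $H_N$, changes $\la b(j)\ra$ by $O(N^{-2})$, and does not decrease the entropy. With the binary entropy $h_2$, we get
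\[
\cE_u(\rho_N^{\rm eq})\ge(1-s)\cE_u(\rho_1)+s\,\cE_u(\rho_2)-\eps h_2(s)-O(N^{-2}).
\]
We have $H_N\ge\dG(K)$. The Gibbs variational principle for $\dG(K-1/2)$ then gives $\cE_u(\rho_2)\ge\la\cN\ra_{\rho_2}/(4N)-C$, with $C$ independent of $C_0$. So $\cE_u(\rho_2)\ge1$ if $C_0$ is large. Since $s/2-\eps h_2(s)\ge-\eps e^{-1/(2\eps)}$, the lower bound \eqref{eq:inf} holds for $\cE_u(\rho_N^{\rm eq})$ as well.

Let $\nu$ and $\rho_N$ be as in Lemma \ref{lem:upper}. By \eqref{eq:variational} and \eqref{eq:nu-u},
\[
\limsup_{N\to\infty}S(\rho_N|\rho_N^{\rm eq})\le S(\nu|\nu_u).
\]
Pinsker's inequality and \eqref{eq:contraction} yield
\[
\limsup_{N\to\infty}\|\rho_N^{\rm eq}-\Gamma_N[u,\nu_u]\|_1\le2\sqrt{2S(\nu|\nu_u)} .
\]
Finally, choose $\nu$ by truncating the density of $\nu_u$ from above and below and normalizing. As the truncation is removed, the right side tends to zero.
\end{proof}

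\end{document}
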